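\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}\newcommand{\II}{\mathbb I}
\newcommand{\OO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\bP}{\mathbf P}
\newcommand{\rR}{\mathrm R}\newcommand{\rT}{\mathrm T}\newcommand{\rL}{\mathrm L}
\newcommand{\sH}{\mathsf H}\newcommand{\s}{\mathsf s}\newcommand{\pt}{\mathsf p}
\newcommand{\aj}{\mathsf{aj}}\newcommand{\ch}{\mathsf{ch}}\newcommand{\td}{\mathsf{td}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\pr}{\mathrm{pr}}
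\newcommand{\lla}{\langle\!\langle}\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\title[Vanishing and Virasoro constraints for stable pairs]{A vanishing theorem behind the Virasoro constraints for stable pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a nonsingular projective 3-fold with $H^{>0}(X,\OO_X)=0$, for example a toric or a Fano 3-fold. We lift the Virasoro constraints for stable pairs on $X$ from integrals to sheaf cohomology: on a derived moduli space of virtual dimension $d$, every tensor product of $d-1$ tautological complexes is acyclic after a twist by one explicit line bundle. The twist involves a theta divisor of the intermediate Jacobian. As consequences, we obtain constraints modulo rational equivalence, the numerical constraints with all insertions, and Virasoro constraints in every codimension of the Chow ring of the base for families of rationally connected 3-folds with $b_3=0$.
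\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Stable pairs}
Let $X$ be a nonsingular projective complex 3-fold satisfying
\begin{equation}\label{hyp}
H^i(X,\OO_X)=0\quad\text{for all } i>0\,.
\end{equation}
Rationally connected 3-folds satisfy \eqref{hyp}, and so do 3-folds with only $(p,p)$-cohomology. Under \eqref{hyp}, the even cohomology of $X$ is spanned by algebraic classes, and the odd cohomology is $H^3(X)=H^{2,1}\oplus H^{1,2}$.

The moduli space $P_n(X,\beta)$ of \cite{PT} parametrizes complexes
\[I=[\OO_X\to F]\]
in degrees $0$ and $1$, where $F$ is a pure 1-dimensional sheaf of class $\beta$ and Euler characteristic $n$, and the cokernel has finite support. We fix a connected component $P\subset P_n(X,\beta)$. Its virtual dimension is
\[d=\int_\beta c_1(X)\,.\]
Let $\II$ be the universal complex on $X\times P$. Projections along $X$ are always denoted by $\pi$. The descendents and their integrals are
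\[\ch_k(\gamma)=-\pi_*\big(\ch_k(\II)\cdot\gamma\big)\,,\quad \gamma\in H^*(X,\CC)\,,\qquad\quad \langle D\rangle=\int_{[P]^{\vir}}D\,.\]

\subsection{Virasoro constraints}\label{sec:vir}
Let $\DD^X$ be the free supercommutative algebra on symbols $\ch_i(\gamma)$, $i\geq0$, which are linear in $\gamma$. For $k\geq-1$, define a derivation $\rR_k$ and an element $\rT_k$ by
\begin{gather*}
\rR_k\,\ch_i(\gamma)=\prod_{j=0}^k(i+p-3+j)\cdot\ch_{i+k}(\gamma)\,,\qquad\gamma\in H^{p,q}(X)\,,\\
\rT_k=-\frac12\sum_{a+b=k+2}(-1)^{p^Lp^R}(a+p^L-3)!\,(b+p^R-3)!\,\ch_a\ch_b(c_1)
+\frac1{24}\sum_{a+b=k}a!\,b!\,\ch_a\ch_b(c_1c_2)\,.
\end{gather*}
Here $\ch_a\ch_b(\gamma)$ is formed with the K\"unneth decomposition of $\Delta_*\gamma$, the two factors have complex degrees $p^L$ and $p^R$, and terms with a negative factorial are dropped. With $\pt$ the point class, the Virasoro operator is
\[\cL_k(D)=\rR_k(D)+\rT_kD+(k+1)!\,\rR_{-1}\big(\ch_{k+1}(\pt)D\big)\,.\]

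\begin{conjecture}[\cite{P1,MOOP,Mor}]\label{conj}
For all $k\geq-1$ and $D\in\DD^X$, we have $\langle\cL_k(D)\rangle=0$.
\end{conjecture}

The conjecture is usually stated after summing over the components $P$. The main theorem of Moreira, Oblomkov, Okounkov, and Pandharipande \cite{MOOP} proves the summed form when $X$ is toric and $D$ contains no descendents of $1$. Moreira \cite{Mor} treats lines on a cubic 3-fold and Hilbert schemes of points of surfaces with $b_1=0$. Parallel constraints for curves, surfaces, and quivers are proven in \cite{BLM,Boj,LM}. A proof of the Virasoro conjecture in Gromov-Witten theory has recently been announced \cite{GW}; by \cite{MOOP}, it implies the stationary part of Conjecture \ref{conj} for 3-folds with $(p,p)$-cohomology satisfying the stationary GW/PT correspondence.

Conjecture \ref{conj} is a relation among numbers. We will show that it comes from the vanishing of individual cohomology groups, and that the vanishing also constrains algebraic cycles and families.

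\subsection{The vanishing theorem}
The scheme $P$ is the truncation of a quasi-smooth derived scheme $\bP$, recalled in Section \ref{sec:der}. All functors on sheaves will be derived. A perfect complex $G$ on $X$ determines a \emph{tautological complex}
\[V(G)=\pi_*(\II\otimes G)\]
on $\bP$. Fix a point $I_0\in P$. Let $J$ be the intermediate Jacobian of $X$, a principally polarized abelian variety. In Section \ref{sec:aj}, we construct the Abel-Jacobi map
\[\aj:\bP\to J\,,\qquad \aj(I_0)=0\,.\]
A \emph{theta divisor} is any effective divisor $\theta\subset J$ representing the principal polarization. Let
\[\mu=\det V(I_0^\vee)\otimes\aj^*\OO_J(\theta)\,.\]
If $X$ has only $(p,p)$-cohomology, then $J$ is a point, $\theta$ is empty, and $\mu=\det V(I_0^\vee)$.

\begin{theorem}\label{main}
Let $X$ satisfy \eqref{hyp}, let $d\geq1$, and let $\theta$ be a theta divisor with $0\notin\theta$. For all perfect complexes $G_1,\dots,G_{d-1}$ on $X$ and all $i\in\ZZ$,
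\[H^i\big(\bP,\ \mu\otimes V(G_1)\otimes\cdots\otimes V(G_{d-1})\big)=0\,.\]
\end{theorem}

The moduli space may be singular, nonreduced, or of excess dimension, and no positivity is required of the $G_i$. Neither \eqref{hyp} nor the condition $0\notin\theta$ can be omitted, see Section \ref{sec:ex}. For the blow-up of $\PP^3$ along a curve, Theorem \ref{main} specializes to Riemann's criterion for a line bundle of degree $g-1$ to have no cohomology.

We write $A^*$ for Chow groups with $\QQ$-coefficients, $\psi^j$ for the Adams operations, and $\II_1,\dots,\II_r$ for the pull-backs of $\II$ to $X^r\times P$.

\begin{corollary}\label{chow}
Let $X$ satisfy \eqref{hyp}. For positive integers with $j_1+\dots+j_r=d-1$,
\[\pr_{X^r*}\Big(\td(T^{\vir})\,\ch(\mu)\prod_{i=1}^r\ch(\psi^{j_i}\II_i)\cap[X^r]\times[P]^{\vir}\Big)=0\ \in A^*(X^r)\,.\]
\end{corollary}

\begin{corollary}\label{num}
Conjecture \ref{conj} holds for every $X$ satisfying \eqref{hyp}, every component $P$, and all insertions.
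\end{corollary}

\subsection{Virasoro constraints in families}\label{sec:fam}
For a family of 3-folds, descendent integrals become cycles on the base, see \cite{P2}. Let
\[\cX\to B\]
be a smooth projective family of rationally connected 3-folds with $b_3=0$ over a nonsingular connected quasi-projective base. Examples are toric fibrations and blow-ups of $\PP^3$ at moving points. The monodromy on the integral cohomology of the fibers is finite. After a finite \'etale cover, we assume it is trivial.

Let $\rho:P\to B$ be a connected component of the relative moduli space of stable pairs, of relative virtual dimension $d$. We normalize the descendents by
\begin{equation}\label{norm}
\s_j(\gamma)=j!\,\pi_*\big(\ch_{j+3-p}(\II)\cdot\gamma\big)\,,\qquad j\geq0\,,\quad\gamma\in A^p(\cX)\,.
\end{equation}
These are operational classes of codimension $j$, and $\s_0(\gamma)$ is a number. Let $\DD$ be the free commutative $\QQ$-algebra on symbols $\s_j(\gamma)$ of degree $j$, linear in $\gamma$, with each $\s_0(\gamma)$ replaced by its value. Let
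\[\langle D\rangle=\rho_*\big(D\cap[P]^{\vir}\big)\in A^*(B)\,.\]
By Lemma \ref{kun}, there is a decomposition $\Delta_*\td(T_{\cX/B})=\sum_i\gamma_i^L\otimes\gamma_i^R$ on $\cX\times_B\cX$ with factors in $A^*(\cX)$. Fix one, let $p_i^L$ be the codimension of $\gamma_i^L$, and define a linear map on polynomials in $z,w$ by
\begin{equation}\label{Gamma}
\Gamma(z^aw^b)=\sum_i(-1)^{3-p_i^L}\,\s_a(\gamma_i^L)\,\s_b(\gamma_i^R)\,.
\end{equation}
With $\pt=c_1c_2/24$, the operators of Section \ref{sec:vir} take the form
\begin{equation}\label{ops}
\begin{gathered}
\rR_k\,\s_j(\gamma)=j\,\s_{j+k}(\gamma)\,,\qquad \rT_k=\sum_{a+b=k}\Gamma(z^aw^b)\,,\\
\rL_k=\rR_k+\rT_k\,,\qquad\cL_k(D)=\rL_k(D)-\rR_{-1}\big(\s_{k+1}(\pt)D\big)\,.
\end{gathered}
\end{equation}

The last term of $\cL_k$ can be absorbed by a localization. The symbol $\ell=\s_1(\pt)$ vanishes on $P$, since $c_1(\II)=0$, and satisfies $\rR_{-1}\ell=1$. So a bracket on $\DD[\ell^{-1}]$ is well-defined by
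\[\lla D/\ell^{s+1}\rra=\frac1{s!}\,\langle\rR_{-1}^sD\rangle\,,\qquad D\in\DD\,,\ s\geq0\,.\]
The operators $\rL_k$ extend to $\DD[\ell^{-1}]$ by the quotient rule for $\rR_k$, and
\begin{equation}\label{loc}
\lla D/\ell\rra=\langle D\rangle\,,\qquad\lla\rL_k(D/\ell)\rra=\langle\cL_k(D)\rangle\,.
\end{equation}
A subscript $m$ will denote the component in $A^m(B)$.

\begin{theorem}\label{fam}
For each $m\geq0$, there are homogeneous polynomials $\Phi_D(h_0,h_1,h_2,\dots)$ of degree $m$ with coefficients in $A^m(B)$, depending linearly on $D\in\DD[\ell^{-1}]$, for which
\[\Phi_D(1,0,0,\dots)=\lla D\rra_m\qquad\text{and}\qquad
\Phi_{\rL_kD}=\sum_{j\geq0}(k+1-j)\,h_j\,\frac{\partial\Phi_D}{\partial h_{j+k}}\quad\text{for all }k\geq0\,.\]
\end{theorem}

In other words, the codimension $m$ theory satisfies every constraint satisfied by the vector $(\partial_z)^m$ in the $m$th symmetric power of the Lie algebra $\QQ[z]\partial_z$. For $m=0$, the polynomials are constant, and we recover $\langle\cL_kD\rangle_0=0$. For $m=1$, they are linear, and we find
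\[(j+k+1)\,\lla\rL_j\rL_kD\rra_1=(j+1)(k+1-j)\,\lla\rL_{j+k}D\rra_1\ \in A^1(B)\,.\]
The vector field for $k=1$ has the integral curve $(1,2t,t^2,0,\dots)$, so $\lla\rL_1^{2m+1}D\rra_m=0$ for all $m$. We make no claim for families with $b_3\neq0$.

\subsection{Path of the proof}
Gromov-Witten theory plays no role. We study the complex
\[\Theta=\pi_*\cHom(\II_1,\II_2)\]
on $\bP\times\bP$, where the subscripts now refer to the two factors of $\bP$. Its projectivization is the diagonal. Grothendieck duality then gives a map $\OO_\Delta\to\det\Theta[d]$ which annihilates products of $d-1$ homomorphisms. After multiplication by a theta function, the same map is the kernel of Serre duality on $\bP$. A perfect pairing can vanish only on the zero space, and Theorem \ref{main} follows.

The description of a diagonal by an Ext complex goes back to Beilinson \cite{Bei} and Ellingsrud-Str{\o}mme \cite{ES}. For the cohomology of tautological bundles on nonsingular Quot schemes, see \cite{MN}. Jiang \cite{Ji} computes the push-forwards of $\OO(j)$ from the projectivization of a two-term complex, and shows that the formula fails for three terms. Because of the obstructions, $\Theta$ has three terms, and Proposition \ref{three} is our substitute. The use of cyclic homology for Abel-Jacobi maps on derived moduli spaces is due to Pridham \cite{Pr}, and Proposition \ref{det} is a derived relative of Bloch's biextension \cite{Bl}. The indexing \eqref{norm} and the link between $\rT_k$ and the Euler pairing are taken from \cite{BLM}. Viewing Virasoro constraints as invariance under changes of variable is standard for matrix models \cite{MM}.

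\subsection{Plan of the paper}
Three-term complexes are studied in Section \ref{sec:three} and applied to stable pairs in Section \ref{sec:diag}, where the toric case of Theorem \ref{main} is proven. The general case is completed in Section \ref{sec:det}. We pass to cycles in Section \ref{sec:cyc} and to the Virasoro operators in Section \ref{sec:op}. Hilbert schemes of points and further examples are discussed in Section \ref{sec:ex}.

\section{Three-term complexes}\label{sec:three}

\subsection{Overview}
We call a derived scheme $S$ over $\CC$ \emph{projective} if $\OO_S$ has bounded coherent cohomology, the truncation of $S$ is projective, and some line bundle on $S$ is ample on the truncation. By Serre vanishing, every perfect complex on $S$ in degrees $\leq0$ receives a map from a vector bundle which is surjective on $\mathcal H^0$. Hence, perfect complexes have finite resolutions by vector bundles.

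Let $\Theta$ be a perfect complex on $S$ of Tor-amplitude $[0,2]$. The derived projectivization
\[\nu:\PP(\Theta)\to S\]
classifies maps $T\to S$ together with a line bundle $N$ on $T$ and a morphism $N\to\Theta_T$ which is nonzero at every point, see \cite{Ji}. Its formation commutes with base change. The universal morphism $\OO(-1)\to\nu^*\Theta$ induces maps
\[\epsilon_j:(\Theta^\vee)^{\otimes j}\to\nu_*\OO(j)\,,\qquad j\geq0\,.\]

\begin{proposition}\label{three}
Let $S$ be projective, and let $\Theta$ have Tor-amplitude $[0,2]$ and rank $1-d$ with $d\geq1$. Suppose that $\dim H^0(\Theta|_s)\leq1$ for all $s\in S$ and that $\PP(\Theta)$ is quasi-smooth. Then there is a morphism
\[\tau:\nu_*\OO(d-1)\to\det\Theta[d]\]
with the following properties:
\begin{enumerate}
\item[(i)] the adjoint $\OO(d-1)\to\nu^!\det\Theta[d]$ is an isomorphism,
\item[(ii)] $\tau\circ\epsilon_{d-1}=0$.
\end{enumerate}
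\end{proposition}

\subsection{The universal case}
Let $E_0,E_1,E_2$ be vector spaces of dimensions $e_0,e_1,e_2$ with
\[e_0\geq1\,,\qquad e_0-e_1+e_2=1-d\,,\]
and let $\mathsf G=\prod_i GL(E_i)$. Let $U$ be the derived zero locus of $yx$ in the space of pairs
\[(x,y)\in\Hom(E_0,E_1)\times\Hom(E_1,E_2)\,.\]
The stack $\cU=[U/\mathsf G]$ classifies vector bundles $E_i$, a map $y:E_1\to E_2$, and a map $E_0\to\fib(y)$. It carries the complex
\[\Theta_\cU=\fib\big(E_0\to\fib(y)\big)\,.\]
A point of $\PP(\Theta_\cU)$ is a line subbundle $N\subset E_0$ with a factorization of $E_0\to\fib(y)$ through $E_0/N$. So $\PP(\Theta_\cU)=[Y/\mathsf G]$, where $Y$ is the derived zero locus of $y\bar x$ in the vector bundle over $\PP(E_0)$ of pairs
\[(\bar x,y)\in\Hom(E_0/N,E_1)\times\Hom(E_1,E_2)\,.\]

The stratum of $U$ on which $\dim\ker x=k$ has dimension
\[e_0e_1+e_1e_2-e_0e_2-k(d-1+k)\,.\]
Since $d\geq1$, the scheme $U$ has the expected dimension and is a classical complete intersection. The same count with $e_0-1$ in place of $e_0$ shows that $Y$ is a classical local complete intersection. The difference of the virtual tangent bundles of $Y$ and $U$ is
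\[\Hom(N,E_0/N)-\Hom(N,E_1)+\Hom(N,E_2)=\Theta_\cU(1)-\OO\,,\]
of rank $-d$ and determinant $\det\Theta_\cU\otimes\OO(1-d)$. By the adjunction formula and equivariant Grothendieck duality,
\[\nu^!\det\Theta_\cU[d]\cong\OO(d-1)\,.\]
Let $\tau_\cU$ be the trace map. Property (i) holds by construction.

The composition $\tau_\cU\circ\epsilon_{d-1}$ is an element of
\[H^d\big(U,\ \Theta_\cU^{\otimes(d-1)}\otimes\det\Theta_\cU\big)^{\mathsf G}\,.\]
Since $U$ is affine, this group is computed by a complex with underlying representation
\[\OO(U)\otimes(E_0\oplus E_1\oplus E_2)^{\otimes(d-1)}\otimes\det E_0\otimes\det E_1^\vee\otimes\det E_2\,.\]
The ring $\OO(U)$ is generated by $E_0\otimes E_1^\vee$ and $E_1\otimes E_2^\vee$. So the center of $GL(E_0)$ acts on the representation with weights at least $e_0>0$. There are no invariants, and (ii) holds.

\subsection{Proof of Proposition \ref{three}}
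Choose a nonzero vector bundle $E_0^\vee\to\Theta^\vee$ which is surjective on $\mathcal H^0$. The fiber has Tor-amplitude $[-1,0]$, and is therefore the cone of a map of vector bundles $E_2^\vee\to E_1^\vee$. We obtain $f:S\to\cU$ with $f^*\Theta_\cU=\Theta$, and a derived base change
\[f':\PP(\Theta)\to[Y/\mathsf G]\,.\]
Let $\tau=f^*\tau_\cU$. Property (ii) is preserved by pull-back. To prove (i), we first show that $f$ is quasi-smooth along the image of $\nu$.

The map $f$ lands in the open set where $\dim\ker x\leq1$. Over this set, $Y\to U$ is a closed immersion. Moreover, $Y$ is nonsingular there: $\bar x$ is injective, and $y$ is an arbitrary map from the cokernel of $\bar x$. Since $\PP(\Theta)$ is quasi-smooth, the cotangent complex $\mathbb L_{f'}=\nu^*\mathbb L_f$ has Tor-amplitude $[-1,0]$. The same then holds for $\mathbb L_f$ in a neighborhood of the image of $\nu$. There, $f$ is quasi-smooth and so of finite Tor-dimension.

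Let $M=\det\Theta_\cU[d]$. Since $\nu$ is a closed immersion, (i) can be checked after applying $\nu_*$. By the universal case, it suffices to see that
\[f^*\cHom(\nu_*\OO_Y,M)\to\cHom(f^*\nu_*\OO_Y,f^*M)\]
is an isomorphism near the image of $\nu$. Resolve $\nu_*\OO_Y$ locally by finite free modules. The map is an isomorphism for the part of the resolution in degrees $\geq-k$. The remainder contributes only in degrees $\geq k-c$, for a constant $c$, because $f$ has finite Tor-dimension and $\OO_S$ is bounded. Now let $k\to\infty$. \qed

\section{The diagonal of the moduli space of stable pairs}\label{sec:diag}

\subsection{The derived structure}\label{sec:der}
Let $\mathfrak M$ be the derived stack of perfect complexes on $X$ \cite{TVa}, with its determinant map to the derived Picard stack \cite{STV}. By \cite[Section 2]{PT}, the scheme $P$ is open in the truncation of the fiber $\det^{-1}(\OO_X)$. Let $\bP$ be the corresponding open derived subscheme of the fiber. Its tangent complex is the traceless part $\pi_*\cHom(\II,\II)_0[1]$, of Tor-amplitude $[0,1]$ and rank $d$. So $\bP$ is quasi-smooth. The associated virtual class is the one of \cite{PT}, since the virtual class of a projective scheme depends only on the $K$-theory class of the obstruction theory \cite{Si}. The GIT polarization of $P$ is a product of powers of line bundles $\det V(\OO_X(m))$, see \cite{ST}. These are defined on $\bP$, so $\bP$ is projective.

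By \eqref{hyp}, the derived Picard stack of $X$ is $\Pic(X)\times B\mathbb G_m$ with $\Pic(X)$ discrete. As $\II$ has rank 1, the map
\begin{equation}\label{open}
\bP\times B\mathbb G_m\to\mathfrak M\,,\qquad(I,N)\mapsto I\otimes N\,,
\end{equation}
is an open immersion. The complex $\Theta=\pi_*\cHom(\II_1,\II_2)$ on $\bP\times\bP$ has rank $1-d$, and
\begin{equation}\label{tvir}
T^{\vir}=\OO-\Delta^*\Theta
\end{equation}
in $K$-theory.

\begin{lemma}\label{diag}
The complex $\Theta$ has Tor-amplitude $[0,2]$, and $\dim H^0(\Theta|_s)\leq1$ at every point. The map $\PP(\Theta)\to\bP\times\bP$ is the diagonal $\Delta$, and the universal morphism is $\mathrm{id}_\II:\OO\to\Delta^*\Theta$.
\end{lemma}

\begin{proof}
Let $I_1,I_2\in P$, and let $M$ be a line bundle on $X$. Since $\mathcal H^1(I_1)$ has finite support and $F_2$ is pure, $\Ext^{<0}(I_1,F_2\otimes M)=0$. Since $F_1$ has codimension 2, $\Ext^{\leq1}(F_1,M)=0$. The triangles $I_j\to\OO_X\to F_j$ therefore give
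\[\Ext^i(I_1,I_2\otimes M)\hookrightarrow\Ext^i(I_1,M)=H^i(X,M)\qquad\text{for }i\leq0\,.\]
For $M=\OO_X$, we see that $\Ext^{<0}(I_1,I_2)=0$ and $\dim\Hom(I_1,I_2)\leq1$. For $M=K_X$, Serre duality and $H^0(K_X)=0$ give $\Ext^{\geq3}(I_2,I_1)=0$.

After scaling, a nonzero map $I_1\to I_2$ commutes with the maps to $\OO_X$. It then induces a map $F_1\to F_2$ compatible with the sections, whose cokernel has finite support. The curve classes agree, so the kernel has finite support and is zero by purity. The Euler characteristics agree, so the cokernel is zero. Hence, every nonzero map $I_1\to I_2$ is an isomorphism.

Whether a map of perfect complexes is an isomorphism can be checked on fibers. So, over any derived base, $\PP(\Theta)$ classifies $I_1$, $I_2$, $N$, and an isomorphism $I_1\otimes N\cong I_2$. By \eqref{open},
\[\PP(\Theta)=(\bP\times B\mathbb G_m)\times_{\mathfrak M}\bP=\bP\,.\qedhere\]
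\end{proof}

\subsection{A criterion for vanishing}

\begin{proposition}\label{crit}
Let $d\geq1$. Let $M',M$ be line bundles on $\bP$, and let
\[\vartheta:\det\Theta\to M'\boxtimes M\]
be a morphism which is invertible along the diagonal. Then, for all $G_1,\dots,G_{d-1}$,
\[R\Gamma\big(\bP,\ M\otimes V(G_1)\otimes\cdots\otimes V(G_{d-1})\big)=0\,.\]
\end{proposition}

\begin{proof}
Composition of homomorphisms defines $\Theta\otimes\pr_1^*V(G)\to\pr_2^*V(G)$ or, equivalently,
\[V(G)\boxtimes V(G)^\vee\to\Theta^\vee\,.\]
Since $\mathrm{id}_\II$ acts as the identity on $V(G)$, the composition with $\epsilon_1:\Theta^\vee\to\Delta_*\OO$ is the evaluation map. Let $\cF=\bigotimes_iV(G_i)$. We conclude that the evaluation $\cF\boxtimes\cF^\vee\to\Delta_*\OO$ factors through $\epsilon_{d-1}$. By Lemma \ref{diag} and Proposition \ref{three}, the composition
\begin{equation}\label{zero}
\cF\boxtimes\cF^\vee\longrightarrow\Delta_*\OO\xrightarrow{\ \vartheta\tau\ }M'\boxtimes M[d]
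\end{equation}
vanishes, and $\vartheta\tau$ is adjoint to an isomorphism $\OO\cong\Delta^!(M'\boxtimes M[d])$.

The dualizing complex $\omega$ of $\bP$ is invertible, because $\bP$ is quasi-smooth. We have $\pr_1^!W=W\boxtimes\omega$ for perfect $W$, and $\Delta^!\pr_1^!=\mathrm{id}$. Therefore,
\[\omega\cong M'\otimes M[d]\,.\]
Let $W=\cF^\vee\otimes M'$. In \eqref{zero}, move $\pr_1^*\cF$ to the right and tensor with $\pr_2^*M'$. We obtain a vanishing composition
\[\pr_2^*W\longrightarrow\Delta_*W\longrightarrow\pr_1^!W\,.\]
The first map is restriction to the diagonal, and the second is adjoint to an automorphism of $W$. Under the adjunction of $\pr_{1*}$ and $\pr_1^!$, the composition corresponds to the evaluation map
\[R\Gamma(\bP,W)\otimes\OO\to W\]
followed by that automorphism. So the evaluation map is zero. It is surjective on global cohomology, hence $R\Gamma(\bP,W)=0$. The Serre dual of $R\Gamma(\bP,W)$ is $R\Gamma(\bP,M\otimes\cF)[d]$.
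\end{proof}

\subsection{The toric case}
If $X$ is toric, then $[\OO_\Delta]\in K_0(X\times X)$ is a sum of external products. The same then holds for $[\Theta]$, so $\det\Theta\cong M'\boxtimes M$. Restriction to $\{I_0\}\times\bP$ shows $M\cong\det V(I_0^\vee)$. Proposition \ref{crit} therefore proves Theorem \ref{main} for toric 3-folds.

\section{Theorem \ref{main}: the determinant of the Ext complex}\label{sec:det}

\subsection{Overview}
In general, $\det\Theta$ differs from an external product by a theta bundle. The identity is needed on the derived scheme, where line bundles are not determined by their restrictions to the truncation. We therefore compute in filtered de Rham cohomology.

\subsection{Filtered de Rham cohomology}
For a projective derived scheme $S$, let $\mathrm{dR}(S)$ be the Hodge-completed derived de Rham complex over $\CC$, and let
\[\sH^i(S,p)=H^i\big(F^p\,\mathrm{dR}(S)\big)\,.\]
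In the analytic topology, $\OO$ denotes the derived structure sheaf, and quotients are cones. We use GAGA for coherent cohomology, line bundles, and maps to abelian varieties. These follow from classical GAGA by induction on the Postnikov tower, see \cite{Po}. We require three standard facts.

\vspace{5pt}
\noindent(a) The complex $\mathrm{dR}(S)$ computes the singular cohomology $H^*(S,\CC)$, by \cite{Bh} and invariance under nilpotent extensions \cite{Go}. Since $\mathrm{dR}(S)/F^1=R\Gamma(S,\OO)$, we have
\[\sH^i(S,p)=H^i(S,\CC)\quad\text{for }p\leq0\,,\qquad\quad\sH^i(S,1)=H^{i-1}(S^{an},\OO/\CC)\,.\]

\noindent(b) If $Y$ is a nonsingular projective variety, then $\sH^i(Y,p)=F^pH^i(Y,\CC)$. The K\"unneth formula on the graded pieces of the Hodge filtration yields a multiplicative decomposition
\[\sH^i(Y\times S,p)=\bigoplus_{r,s}H^{r,s}(Y)\otimes\sH^{i-r-s}(S,p-r)\,.\]

\noindent(c) Negative cyclic homology is naturally and multiplicatively given by
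\[HC^-_j(S)=\prod_p\sH^{2p-j}(S,p)\,,\]
see \cite{TVe}. The Chern character to $HC_0^-$ defines classes $\ch_p:K_0(S)\to\sH^{2p}(S,p)$, normalized to agree with the usual ones on nonsingular projective varieties \cite{We}.

\vspace{5pt}
Every vector bundle on $S$ is pulled back from a product of Grassmannians. So the following properties reduce to the nonsingular case: $\ch_p$ lifts the topological Chern character, $\ch_p(E^\vee)=(-1)^p\ch_p(E)$, $\ch_1(E)=c_1(\det E)$, and $c_1$ is, up to a nonzero constant, the natural map
\[\Pic(S)=H^1(S^{an},\OO/\ZZ)\to H^1(S^{an},\OO/\CC)=\sH^2(S,1)\,.\]
In particular, we have an exact sequence
\begin{equation}\label{flat}
H^1(S,\CC/\ZZ)\to\Pic(S)\xrightarrow{\,c_1\,}\sH^2(S,1)\,.
\end{equation}

\begin{lemma}\label{grr}
If $X$ satisfies \eqref{hyp} and $\xi\in K_0(X\times S)$, then $\ch(\pi_*\xi)=\int_X\ch(\xi)\,\td(X)$ in $\prod_p\sH^{2p}(S,p)$.
\end{lemma}

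\begin{proof}
The functor $\pi_*$ is $R\Gamma\otimes\mathrm{id}$ on $\mathrm{Perf}(X)\otimes\mathrm{Perf}(S)$. Negative cyclic homology is a lax monoidal functor of dg categories, and the Chern character is natural. So, in the decomposition (b), we have $\ch(\pi_*\xi)=(t\otimes\mathrm{id})\,\ch(\xi)$, where $t:HC_*^-(X)\to HC_*^-(\CC)$ is induced by $R\Gamma$. A class in $H^{r,s}(X)$ has degree $r-s$ in $HC^-_*(X)$. By parity, $t$ vanishes on $H^3(X)$. The even cohomology has degree 0 and is spanned by Chern characters of perfect complexes. There, $t=\int_X(-)\,\td(X)$ by Hirzebruch-Riemann-Roch.
\end{proof}

\subsection{The Abel-Jacobi map}\label{sec:aj}
Let $\Lambda=H^3(X,\ZZ)/\text{torsion}$, so that $J=H^{1,2}/\Lambda$. The identity of $\Lambda$ defines a Hodge class
\[u\in H^3(X)\otimes H^1(J)\,,\qquad u\in\sH^4(X\times J,2)\,.\]
In a basis $\eta_i$ of $H^{2,1}$, we have $u=\sum_i(\bar\eta_i\,dz_i+\eta_i\,d\bar z_i)$ and
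\[\frac12\int_Xu^2=\sum_{i,j}\Big(\int_X\eta_j\bar\eta_i\Big)\,dz_i\wedge d\bar z_j\,.\]
Since $H^5(X)=0$, all of $H^3(X)$ is primitive, and $-\sqrt{-1}\int_X\eta\bar\eta>0$ for nonzero $\eta\in H^{2,1}$. So the above form is positive. It is the principal polarization:
\begin{equation}\label{pol}
c_1(\OO_J(\theta))=\frac12\int_Xu^2\,.
\end{equation}

Let $b$ be the $H^3(X)$-component of $-\ch_2(\II)$. By (b),
\[b=b^{1,2}+b^{2,1}\ \in\ H^{1,2}\otimes\sH^1(\bP,1)\ \oplus\ H^{2,1}\otimes H^1(P,\CC)\,.\]

\begin{lemma}\label{aj}
Up to homotopy, there is a unique map $\aj:\bP\to J$ with $\aj^*u=b$ and $\aj(I_0)=0$.
\end{lemma}

\begin{proof}
The group $[S,J]$ of homotopy classes of maps is $H^0(S^{an},(H^{1,2}\otimes\OO)/\Lambda)$. The complex $(H^{1,2}\otimes\OO)/\Lambda$ is the homotopy fiber product of $\Lambda[1]$ and $H^{1,2}\otimes\OO/\CC$ over $H^{1,2}[1]$. We obtain an exact sequence, natural in $S$,
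\[H^0(S,H^{1,2})\to[S,J]\to H^1(S,\Lambda)\oplus\big(H^{1,2}\otimes\sH^1(S,1)\big)\to H^1(S,H^{1,2})\,.\]
The identity of $J$ is sent to $(u,u^{1,2})$, so a map $f$ is sent to $(f^*u,f^*u^{1,2})$.

The image $b^{top}$ of $b$ in singular cohomology is a K\"unneth component of $c_2(\II)$, and lies in $H^1(P,\Lambda)$. The classes $b^{top}$ and $b^{1,2}$ have the same image in $H^1(P,H^{1,2})$. So they come from a map $\bP\to J$, unique up to translation. The remaining component $b^{2,1}$ is determined by $b^{top}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\delta:\bP\times\bP\to J$ be the difference $\aj\circ\pr_2-\aj\circ\pr_1$, and let
\[\mathcal M=\det\Theta\otimes\delta^*\OO_J(\theta)\,.\]
The restriction of $\mathcal M$ to $\{I_0\}\times\bP$ is $\mu$. Let $\mu'$ be the restriction to $\bP\times\{I_0\}$.

\begin{proposition}\label{det}
We have $\mathcal M\cong\mu'\boxtimes\mu$.
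\end{proposition}

\begin{proof}
We write $\equiv$ for equality in $\sH^2(\bP\times\bP,1)$ modulo classes pulled back from the two factors. Expand $\ch(\II)$ according to (b). The coefficients of even classes, of $H^{1,2}$, and of $H^{2,1}$ lie respectively in the groups
\[\sH^{2j}(\bP,j),\ j\geq0\,,\qquad\sH^{2j-1}(\bP,j),\ j\geq1\,,\qquad\sH^{2j+1}(\bP,j),\ j\geq0\,.\]
The groups with smaller $j$ vanish by (a), and $\sH^0(\bP,0)=\CC$. By Lemma \ref{grr}, the class $c_1(\det\Theta)$ is the part of
\[\int_X\ch(\II_1^\vee)\,\ch(\II_2)\,\td(X)\]
with total index $j=1$. In every term formed from even classes of $X$, one of the two coefficients is a constant. The terms formed from odd classes involve only $\ch_2$. So, with $b_i=\pr_i^*b$,
\[c_1(\det\Theta)\equiv\int_Xb_1b_2\,.\]
By \eqref{pol} and Lemma \ref{aj},
\[c_1(\delta^*\OO_J(\theta))=\frac12\int_X(b_2-b_1)^2\equiv-\int_Xb_1b_2\,.\]
Hence $c_1(\mathcal M)\equiv0$. Restricting to the two slices through $(I_0,I_0)$, we find $c_1(\mathcal M)=c_1(\mu'\boxtimes\mu)$. By \eqref{flat}, the two line bundles differ by a rank 1 local system on $P\times P$. Every such local system is an external product. So $\mathcal M$ is an external product, necessarily of its restrictions to the slices.
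\end{proof}

The canonical section of $\OO_J(\theta)$ now gives a morphism $\vartheta:\det\Theta\to\mu'\boxtimes\mu$. Since $\delta$ vanishes on the diagonal and $0\notin\theta$, the morphism $\vartheta$ is invertible along the diagonal. Theorem \ref{main} follows from Proposition \ref{crit}. \qed

\section{Cycle relations}\label{sec:cyc}

\subsection{Proof of Corollary \ref{chow}}\label{sec:adams}
We use two general results. First, for a perfect complex $E$ in characteristic 0, the class $\psi^j[E]$ is the trace of a cyclic permutation on $E^{\otimes j}$. It is therefore an integer combination of the classes of Schur functors of $E$, which are direct summands of $E^{\otimes j}$. Second, if $\rho$ is a projective quasi-smooth map to a nonsingular variety, then virtual Riemann-Roch \cite{CK,FG,Kh} states
\begin{equation}\label{vrr}
\ch(\rho_*E)=\rho_*\big(\ch(E)\,\td(T_\rho^{\vir})\cap[\,\cdot\,]^{\vir}\big)
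\end{equation}
for perfect complexes $E$ on the derived domain.

Consider the push-forward to $X^r$ of
\begin{equation}\label{tensor}
\mu\otimes\II_1^{\otimes j_1}\otimes\cdots\otimes\II_r^{\otimes j_r}\,.
\end{equation}
Its fibers vanish by Theorem \ref{main}, applied to skyscraper sheaves $G_i$. So the push-forward of \eqref{tensor}, and of each direct summand, is zero. Now apply \eqref{vrr}. \qed

\subsection{Families}
Let $\cX\to B$ be as in Section \ref{sec:fam}. The construction of Section \ref{sec:der} applies relative to $B$, see \cite{HT,STV}, and commutes with derived base change. The relative moduli space is quasi-smooth over $B$, and \eqref{tvir} holds for the relative virtual tangent bundle.

For a rationally connected 3-fold $X$ with $b_3=0$, the integral cycle class maps $CH^i(X)\to H^{2i}(X,\ZZ)$ are bijective. For $i=2$, injectivity is due to Bloch and Srinivas \cite{BS}, and surjectivity to Voisin \cite{Vo}.

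\begin{lemma}\label{kun}
{\rm(i)} There are classes $\zeta_i\in A^*(\cX)$ which restrict to a basis of the cohomology of each fiber. For every variety $Y\to B$, they generate $A_*(\cX\times_BY)$ over $A_*(Y)$.

{\rm(ii)} After a proper, surjective, generically finite base change with nonsingular source, there is a class $v\in K_0(\cX)$ satisfying $v|_{X_b}=[I]$ for all $b\in B$ and all $I\in P$ over $b$.
\end{lemma}

\begin{proof}
Cycles on a very general fiber spread out after a base change as in (ii). Pushing forward and using the triviality of the monodromy, we obtain the $\zeta_i$.

Let $K$ be the residue field of a scheme point of $Y$. Since $\overline K\cong\CC$, the dimension of $A^*(X_{\overline K})$ is the total Betti number of the fiber. The intersection matrix of the $\zeta_i$ is invertible, so they form a basis of $A^*(X_{\overline K})$ and of the subspace $A^*(X_K)$. Part (i) follows from the localization sequence and Noetherian induction.

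On a fiber, a $K$-theory class of rank 0 and trivial determinant is supported in codimension 2. It is determined by its second Chern class in $CH^2=H^4(X_b,\ZZ)$ and its Euler characteristic, and all values occur. On a very general fiber, choose such a class with the invariants of $F$ and spread it out. The invariants are constant in the family, so the spread class restricts to $[F]$ for every stable pair. Subtracting it from $[\OO_\cX]$ gives $v$.
\end{proof}

The case $Y=\cX$ of (i) provides the decomposition of the diagonal used in \eqref{Gamma}.

\subsection{A single 3-fold}\label{sec:abs}
We put a single $X$ satisfying \eqref{hyp} in the same notation. For $\gamma\in H^{p,q}(X)$, define $\s_j(\gamma)$ by \eqref{norm}. Let $\DD$ be the free supercommutative $\CC$-algebra on these symbols, with $\s_0(\gamma)$ replaced by its value when $\gamma$ is even. Define $\Gamma$ by \eqref{Gamma}, using only the \emph{even} K\"unneth terms of $\Delta_*\td(X)$.

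The descendents $\ch_i(\gamma)$ with $i+p-3<0$ have negative cohomological degree. Setting them to zero gives a surjection $\DD^X\to\DD$, which carries the operators of Section \ref{sec:vir} to \eqref{ops}. Only $\rT_k$ requires comment. In $\Delta_*\td_e(X)$, we have $p^L+p^R=3+e$. For even $e$, the sign in \eqref{Gamma} changes when the factors are swapped, so these terms cancel in $\rT_k$. The terms $\td_1=c_1/2$ and $\td_3=c_1c_2/24$ give the two sums of Section \ref{sec:vir}.

The bracket $\langle\prod_{i=1}^r\s_{j_i}(\gamma_i)\rangle$ pairs an algebraic class on $X^r$ with $\bigotimes\gamma_i$. By Hodge type and dimension, it vanishes unless $\sum j_i=d$.

\subsection{The exponential relations}
For a power series $F=\sum F_jz^j$, let $\s_F(\gamma)=\sum F_j\,\s_j(\gamma)$. Let
\[\mathsf E=\exp\Gamma\Big(\log\frac{e^z-e^w}{z-w}\Big)\,.\]

\begin{proposition}\label{exp}
Both for a single $X$ satisfying \eqref{hyp} and for a family as in Section \ref{sec:fam},
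\[\Big\langle\mathsf E\cdot\prod_{i=1}^r\s_{e^{j_iz}}(\gamma_i)\Big\rangle=0\]
for all classes $\gamma_i$ and all integers $j_i\geq0$ with $\sum j_i=d-1$.
\end{proposition}

\begin{proof}
\textbf{Families.} A base change as in Lemma \ref{kun}(ii) is injective on $A^*(B)$ and compatible with the bracket, so we may assume $v$ exists. The line bundle $\lambda=\det V(v^\vee)$ restricts to $\mu$ on every component of every derived fiber. By Theorem \ref{main},
\[\rho_*\big(\lambda\otimes V(G_1)\otimes\cdots\otimes V(G_{d-1})\big)=0\]
for all perfect $G_i$ on $\cX$. The classes $\gamma=\ch(G)\,\td(T_{\cX/B})$ span $A^*(\cX)$ and satisfy $\s_{e^{jz}}(\gamma)=\ch(\psi^jV(G))$. Factors with $j=0$ are constants. The argument of Section \ref{sec:adams} therefore proves the claim with $\td(T^{\vir})\,\ch(\lambda)$ in place of $\mathsf E$.

By Riemann-Roch, $\ch(\Delta^*\Theta)=\Gamma(e^{w-z})$. From \eqref{tvir} and
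\[\frac{e^z-e^w}{z-w}=e^w\cdot\frac{1-e^{-(w-z)}}{w-z}\,,\]
we find $\mathsf E=\td(T^{\vir})\,e^{\Gamma(w)}$. Both $\Gamma(w)$ and $c_1(\lambda)$ are of the form $\s_1(\gamma)$ for a class $\gamma$ restricting to $\ch(I^\vee)\,\td(X_b)$ on the fibers. By Lemma \ref{kun}(i), two such classes differ by an element of $A^{>0}(B)\cdot A^*(\cX)$. So $\Gamma(w)-c_1(\lambda)$ is pulled back from $A^1(B)$, and the claim follows from the projection formula.

\vspace{6pt}
\noindent\textbf{A single 3-fold.} We first show
\begin{equation}\label{Emu}
\mathsf E=\td(T^{\vir})\,\ch(\mu)\ \in H^*(P)\,.
\end{equation}
Let $o_k$ be the $H^3(X)$-component of $\ch_k(\II)$. By Riemann-Roch,
\[\ch(\Delta^*\Theta)=\Gamma(e^{w-z})+\sum_{k,l}(-1)^k\int_Xo_ko_l\,.\]
Terms with $k+l$ odd cancel in pairs, so the sum contributes only to the odd Chern characters. The class $\widehat A=\td\cdot e^{-c_1/2}$ depends only on the even Chern characters. Hence,
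\[\mathsf E=e^{\Gamma(z+w)/2}\,\exp\Gamma\Big(\log\frac{\sinh((w-z)/2)}{(w-z)/2}\Big)=e^{\Gamma(z+w)/2}\,\widehat A(T^{\vir})\,.\]
On the slices through $(I_0,I_0)$, odd classes do not contribute to $\ch(\Theta)$, so
\[c_1(\mu)=\Gamma(w)+\aj^*[\theta]\,,\qquad c_1(\mu')=-\Gamma(z)+\aj^*[\theta]\,.\]
Restricting Proposition \ref{det} to the diagonal gives $c_1(\mu)+c_1(\mu')=-c_1(T^{\vir})$. So $2c_1(\mu)=\Gamma(z+w)-c_1(T^{\vir})$, which proves \eqref{Emu}.

For $j>0$ and $\gamma\in H^{p,q}(X)$, we have
\[\s_{e^{jz}}(\gamma)=j^{p-3}\,\pi_*\big(\ch(\psi^j\II)\cdot\gamma\big)\,.\]
For $j=0$, the class $\s_0(\gamma)$ is a constant if $\gamma$ is even, vanishes if $\gamma\in H^{2,1}$, and lies in $\aj^*H^{0,1}(J)$ if $\gamma\in H^{1,2}$. Let $\Xi$ be the product of $\mathsf E$ with the factors having $j_i>0$. We must prove
\begin{equation}\label{odd}
\int_{[P]^{\vir}}\Xi\cdot\aj^*\eta=0\qquad\text{for all }\eta\in H^{0,s}(J)\,,\ s\geq0\,.
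\end{equation}

Let $\mathcal P$ be the Poincar\'e bundle on $J\times\widehat J$. For $y$ in a dense open set $\widehat J^\circ\subset\widehat J$, the bundle $\OO_J(\theta)\otimes\mathcal P_y$ is associated to a theta divisor avoiding $0$. Twist \eqref{tensor} by $\aj^*\mathcal P$. By Theorem \ref{main}, the push-forward to $X^r\times\widehat J$ vanishes over $X^r\times\widehat J^\circ$. As in Section \ref{sec:adams}, the class
\[\xi=\int_{[P]^{\vir}}\Xi\cdot\aj^*\ch(\mathcal P)\ \in H^*(\widehat J)\]
restricts to zero on $\widehat J^\circ$. The kernel of $H^s(\widehat J)\to H^s(\widehat J^\circ)$ is spanned by Gysin images from resolutions of proper subvarieties \cite{De}, so the $(s,0)$-component of $\xi$ vanishes. The corresponding component of $\ch(\mathcal P)$ is a nondegenerate tensor in $H^{0,s}(J)\otimes H^{s,0}(\widehat J)$. This proves \eqref{odd}.
\end{proof}

\section{Theorem \ref{fam}: Virasoro constraints}\label{sec:op}

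\subsection{Overview}
The remaining argument is formal and uses only Proposition \ref{exp}. We treat families and the setting of Section \ref{sec:abs} together. In the latter, $m=0$ and the bracket takes values in $\CC$. In both cases, $\lla\,\cdot\,\rra_m$ vanishes outside degree $d-1+m$.

\subsection{Changes of variable}
Let $\widehat\DD$ be the algebra of series $\sum_{n\geq n_0}D_n$, where $D_n\in\DD[\ell^{-1}]$ has degree $n$. A series
\[g(z)=g_1z+g_2z^2+\cdots\,,\qquad g_1\neq0\,,\]
defines a continuous automorphism of $\widehat\DD$ by $g^*\s_F(\gamma)=\s_{F\circ g}(\gamma)$. Here we use that $g^*\ell=g_1\ell+g_2\s_2(\pt)+\cdots$ is invertible. Let
\[g\star D=g_1^{1-d}\,\exp\Gamma\Big(\log\frac{g(z)-g(w)}{g_1(z-w)}\Big)\cdot g^*D\,.\]
Difference quotients are multiplicative under composition, so
\begin{equation}\label{act}
g\star(f\star D)=(f\circ g)\star D\,.
\end{equation}
Since $\Gamma(1)=1-d$, the definitions \eqref{ops} give
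\begin{equation}\label{inf}
(z+\varepsilon z^{k+1})\star D=D+\varepsilon\,\rL_kD+O(\varepsilon^2)\,,\qquad(az)\star D=a^{\deg D+1-d}\,D
\end{equation}
for $k\geq0$ and homogeneous $D$.

\begin{lemma}\label{res}
If $D\in\DD[\ell^{-1}]$ is homogeneous of degree $n<d-1$, then $\lla(e^z-1)\star D\rra=0$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the algebra of descendent classes on $P$. Applying $e^{c\rR_{-1}}$ and then evaluating on $P$ defines a homomorphism
\[\sigma:\DD[\ell^{-1}]\to\mathcal A[c^{\pm1}]\,,\qquad\s_F(\gamma)\mapsto\s_{F(z+c)}(\gamma)\,,\quad\ell\mapsto c\,.\]
Elements of $\DD$ of large degree vanish on $P$, so $\sigma$ extends to $\widehat\DD\to\mathcal A((c))$. By definition,
\[\lla\,\cdot\,\rra=\Res_{c=0}\,\langle\sigma(\,\cdot\,)\rangle\,dc\,.\]

Let $g=e^z-1$ and $t=e^c$. We say that a product $\prod\s_{e^{j_iz}}(\gamma_i)$ with $j_i\geq0$ has \emph{weight} $\sum j_i$. We have $g\star D=\mathsf E\cdot g^*D$ and
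\[\sigma(\mathsf E)=t^{1-d}\,\mathsf E\,,\qquad\sigma\big(g^*\s_j(\gamma)\big)=\sum_{i=0}^j\binom ji(-1)^{j-i}\,t^i\,\s_{e^{iz}}(\gamma)\,.\]
In particular, $\sigma(g^*\ell)=t\kappa-1$, where $\kappa=\s_{e^z}(\pt)$ has weight 1 and $\kappa-1$ is nilpotent. Write $D=N/\ell^s$ with $N\in\DD$. Then $\sigma(g^*N)$ is a polynomial $N(t)$ of degree at most $n+s$, whose coefficient of $t^i$ is a linear combination of products of weight $i$. We obtain
\[\lla g\star D\rra=\Res_{t=1}\Big\langle\mathsf E\,\frac{N(t)}{(t\kappa-1)^s}\Big\rangle\frac{dt}{t^d}\,.\]
The differential is rational in $t$, with poles only at $0,1,\infty$. At $\infty$, it is $O(t^{n-d})\,dt$ with $n-d\leq-2$, so there is no residue. At $0$, the residue is the bracket of $\mathsf E$ with a combination of products of weight $d-1$, which vanishes by Proposition \ref{exp}. (If $d\leq0$, there is no pole at $0$.) The residue theorem completes the proof.
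\end{proof}

\subsection{Proof of Theorem \ref{fam} and Corollary \ref{num}}
To a change of variable $g$, we associate the series
\[h_g=g'\circ g^{-1}=h_0+h_1z+h_2z^2+\cdots\,,\qquad h_0=g_1\neq0\,.\]
Every series with $h_0\neq0$ arises from a unique $g$, the solution of $g'=h(g)$ with $g(0)=0$. The coefficients of $g$ are polynomials in the $h_j$. Hence,
\[\Phi_D(h_g)=\lla g\star D\rra_m\]
defines a polynomial in $h_0^{\pm1},h_1,h_2,\dots$. Taking $g=z$ gives $\Phi_D(1,0,\dots)=\lla D\rra_m$. We verify the other properties in three steps.

\vspace{6pt}
\noindent\textbf{Step 1.} \emph{The action of $\rL_k$.} By \eqref{act}, we have $\Phi_{f\star D}(h_g)=\Phi_D(h_{f\circ g})$. By the chain rule,
\begin{equation}\label{chain}
h_{f\circ g}\circ f=f'\cdot h_g\,.
\end{equation}
For $f=z+\varepsilon z^{k+1}$, the first order variation of $h$ is
\[(k+1)z^kh-z^{k+1}h'=\sum_{j\geq0}(k+1-j)\,h_j\,z^{j+k}\,.\]
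Together with \eqref{inf}, this is the formula for $\Phi_{\rL_kD}$.

\vspace{6pt}
\noindent\textbf{Step 2.} \emph{Homogeneity.} Replacing $g(z)$ by $g(az)$ multiplies $h_g$ by $a$. By \eqref{act} and \eqref{inf}, it multiplies the part of $g\star D$ of degree $d-1+m$ by $a^m$. So $\Phi_D$ is homogeneous of degree $m$.

\vspace{6pt}
\noindent\textbf{Step 3.} \emph{There is no pole along $h_0=0$.} Otherwise, $\Phi_D=h_0^{-r}Q$ with $r>0$ and $Q$ a homogeneous polynomial not divisible by $h_0$. By homogeneity, $Q$ is nonzero at some series of the form
\[h^\circ=z+h_2z^2+h_3z^3+\cdots\,.\]
The equation $zf'=h^\circ(f)$ has a solution $f=z+f_2z^2+\cdots$, since it expresses $(n-1)f_n$ in terms of earlier coefficients. For $\varepsilon\neq0$, let
\[g_\varepsilon(z)=f\big(\varepsilon(e^z-1)\big)\,.\]
The series associated to $\varepsilon(e^z-1)$ is $\varepsilon+z$. By \eqref{chain},
\[h_{g_\varepsilon}=h^\circ+\varepsilon\,f'\circ f^{-1}\,,\]
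with constant term $\varepsilon$. So $\Phi_D(h_{g_\varepsilon})$ has a pole of order $r$ at $\varepsilon=0$.

On the other hand, decompose $f\star D=\sum_nD_n$ by degree. By \eqref{act} and \eqref{inf},
\[\Phi_D(h_{g_\varepsilon})=\sum_n\varepsilon^{n+1-d}\,\lla(e^z-1)\star D_n\rra_m\,.\]
By Lemma \ref{res}, no negative powers of $\varepsilon$ occur, a contradiction.

\vspace{6pt}
Theorem \ref{fam} is proven. For a single $X$, we have $m=0$, so $\Phi_D$ is constant and $\lla\rL_kD\rra=0$ for $k\geq0$. Corollary \ref{num} follows from \eqref{loc}, the operator $\cL_{-1}$ being zero on $\DD$. \qed

\section{Examples}\label{sec:ex}

\subsection{Hilbert schemes of points of surfaces}
Let $S$ be a nonsingular projective surface and $X=S\times\PP^1$. As in \cite{MOOP}, we use
\[P_n(X,n[\PP^1])\cong\Hilb^n(S)\,.\]
The space is nonsingular of the expected dimension $2n$, so $\bP=P$. The complex $\II$ is pulled back from the universal ideal sheaf $\mathcal I$, and $\det V(I_0^\vee)=(\det\OO^{[n]})^{-1}$. Writing $\pi$ for the projection along $S$, we obtain the following case of Theorem \ref{main}.

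\begin{corollary}
If $p_g(S)=q(S)=0$ and $n\geq1$, then, for all perfect complexes $G_i$ on $S$,
\[H^*\Big(\Hilb^n(S),\ (\det\OO^{[n]})^{-1}\otimes\bigotimes_{i=1}^{2n-1}\pi_*(\mathcal I\otimes G_i)\Big)=0\,.\]
\end{corollary}

The case $n=1$ shows that \eqref{hyp} cannot be omitted. Let $M$ be any line bundle on $P=S$. If $M\otimes V(G)$ is acyclic for all skyscraper sheaves $G$, then the evaluation map
\[R\Gamma(S,M)\otimes\OO_S\to M\]
is an isomorphism. So $M\cong\OO_S$ and $H^{>0}(S,\OO_S)=0$. If $p_g(S)$ or $q(S)$ is positive, the conclusion of Theorem \ref{main} therefore fails for every line bundle. We do not know whether there is an analogue for 3-folds on which only $H^3(X,\OO_X)$ is nonzero.

\subsection{The theta divisor}
Let $X$ be the blow-up of $\PP^3$ along a nonsingular connected curve $C$ of genus $g$, and let $\beta$ be the class of an exceptional fiber. Then $P_1(X,\beta)=C$ and $d=1$. The variety $J$ is the Jacobian of $C$, and $\aj$ is the classical Abel-Jacobi map based at $x_0=I_0$. The standard fully faithful functor $D^b(C)\to D^b(X)$ sends points to fibers, from which we find $\det V(I_0^\vee)=\OO_C(-x_0)$. So
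\[\mu=\aj^*\OO_J(\theta)\otimes\OO_C(-x_0)\]
has degree $g-1$. By Riemann's theorem, $\mu$ is acyclic if and only if $0\notin\theta$. The condition on $\theta$ in Theorem \ref{main} is therefore sharp.

For lines on a cubic 3-fold, $P$ is the Fano surface and $d=2$. The universal line maps to $X$ with degree 6. Theorem \ref{main} says that the pull-back of $\mu$ to the universal line has push-forward $\OO_X^{\oplus6}$.

\subsection{An obstructed example in degree 1 for $\PP^3$}
The space $P_2(\PP^3,\mathsf L)$ is the variety of flags consisting of a point on a line. It has dimension 5, while $d=4$. Let $\mathsf H$ be the hyperplane class of the point and $\mathsf S$ the Pl\"ucker class of the line. The obstruction bundle is $\OO(2\mathsf H+\mathsf S)$, and $\mu=\OO(2\mathsf S-2\mathsf H)$.

Let $x_1,x_2,x_3\in\PP^3$ be general points, and let $\mathbb F$ be the universal sheaf. Direct calculation gives the virtual Euler characteristics
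\[\chi^{\vir}(\mu)=-6\,,\qquad\chi^{\vir}(\mu\otimes\mathbb F_{x_1})=0\,,\qquad\chi^{\vir}(\mu\otimes\mathbb F_{x_1}\otimes\mathbb F_{x_2})=2\,.\]
No line contains all three points. Since $[V(\OO_x)]=1-[\mathbb F_x]$, we have
\[\chi^{\vir}\big(\mu\otimes V(\OO_{x_1})\otimes V(\OO_{x_2})\otimes V(\OO_{x_3})\big)=-6-3\cdot0+3\cdot2=0\,,\]
in agreement with Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{Bei} A.~Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).
\bibitem{Bh} B.~Bhatt, \emph{Completions and derived de Rham cohomology}, arXiv:1207.6193.
\bibitem{Bl} S.~Bloch, \emph{Cycles and biextensions}, Contemp. Math. 83 (1989).
\bibitem{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem{Boj} A.~Bojko, \emph{Universal Virasoro constraints for quivers with relations}, arXiv:2310.18311.
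\bibitem{BLM} A.~Bojko, W.~Lim, and M.~Moreira, \emph{Virasoro constraints for moduli of sheaves and vertex algebras}, Invent. Math. 236 (2024).
\bibitem{CK} I.~Ciocan-Fontanine and M.~Kapranov, \emph{Virtual fundamental classes via dg-manifolds}, Geom. Topol. 13 (2009).
\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem{ES} G.~Ellingsrud and S.~A.~Str{\o}mme, \emph{Towards the Chow ring of the Hilbert scheme of $\PP^2$}, J. Reine Angew. Math. 441 (1993).
\bibitem{FG} B.~Fantechi and L.~G\"ottsche, \emph{Riemann-Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).
\bibitem{Go} T.~Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology}, Ann. of Math. 124 (1986).
\bibitem{HT} D.~Huybrechts and R.~P.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira-Spencer classes}, Math. Ann. 346 (2010).
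\bibitem{Ji} Q.~Jiang, \emph{Derived projectivizations of complexes}, arXiv:2202.11636.
\bibitem{Kh} A.~Khan, \emph{K-theory and G-theory of derived algebraic stacks}, arXiv:2012.07130.
\bibitem{LM} W.~Lim and M.~Moreira, \emph{Virasoro constraints and representations for quiver moduli spaces}, arXiv:2403.13982.
\bibitem{MN} A.~Marian and A.~Negu\c{t}, \emph{Derived categories of Quot schemes on smooth curves and tautological bundles}, arXiv:2411.08695.
\bibitem{MM} A.~Mironov and A.~Morozov, \emph{On the origin of Virasoro constraints in matrix models: Lagrangian approach}, Phys. Lett. B 252 (1990).
\bibitem{Mor} M.~Moreira, \emph{Virasoro conjecture for the stable pairs descendent theory of simply connected 3-folds}, arXiv:2008.13746.
\bibitem{MOOP} M.~Moreira, A.~Oblomkov, A.~Okounkov, and R.~Pandharipande, \emph{Virasoro constraints for stable pairs on toric 3-folds}, arXiv:2008.12514.
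\bibitem{P1} R.~Pandharipande, \emph{Descendents for stable pairs on 3-folds}, arXiv:1703.01747.
\bibitem{P2} R.~Pandharipande, \emph{Moduli of curves and moduli of sheaves}, arXiv:2501.15607.
\bibitem{PT} R.~Pandharipande and R.~P.~Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).
\bibitem{Po} M.~Porta, \emph{GAGA theorems in derived complex geometry}, J. Algebraic Geom. 28 (2019).
\bibitem{Pr} J.~P.~Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, arXiv:1208.3111.
\bibitem{STV} T.~Sch\"urg, B.~To\"en, and G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, arXiv:math/0509076.
\bibitem{ST} J.~Stoppa and R.~P.~Thomas, \emph{Hilbert schemes and stable pairs: GIT and derived category wall crossings}, Bull. Soc. Math. France 139 (2011).
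\bibitem{TVa} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{TVe} B.~To\"en and G.~Vezzosi, \emph{Alg\`ebres simpliciales $S^1$-\'equivariantes, th\'eorie de de Rham et th\'eor\`emes HKR multiplicatifs}, Compos. Math. 147 (2011).
\bibitem{Vo} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi-Yau threefolds}, Adv. Stud. Pure Math. 45 (2006).
\bibitem{We} C.~Weibel, \emph{The Hodge filtration and cyclic homology}, $K$-Theory 12 (1997).
\bibitem{GW} \emph{An AI-generated proof of Virasoro conjecture for Gromov-Witten invariants}, arXiv:2612.22837.
\end{thebibliography}
\end{document}
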